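\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\mca}[1]{{\mathcal{#1}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}

\title{Brill--Noether loci of curves on cubic surfaces and a helix of line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
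\begin{document}

\maketitle

\begin{abstract}
We stratify the Picard varieties of a general curve in a linear system on a smooth cubic surface. We show that a stratum is nonempty exactly when some explicit inequalities hold, that it is then smooth, and that its dimension is given by a quadratic polynomial. This determines the nonemptiness and the dimension of every Brill--Noether locus $W^{r}_{d}$ of a general curve on a del Pezzo surface of degree at least three.
\end{abstract}

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g$ over $\bb{C}$. Its Brill--Noether loci are
$$W^{r}_{d}(C)=\{L\in\Pic^{d}(C)\mid h^{0}(L)\geq r+1\}.$$
If $C$ has general moduli and $g-d+r\geq 0$, then $W^{r}_{d}(C)$ has dimension $g-(r+1)(g-d+r)$, and it is empty when this number is negative (\cite{GH}).

Curves which come with a given map to projective space usually violate this theorem, and a basic problem is to find what replaces it (see \cite[Question 3.2]{Vo}). For general covers of $\bb{P}^{1}$, the dimensions were found by Pflueger and Jensen--Ranganathan (\cite{Pf}, \cite{JR}), and a refinement by splitting types was given by H.~Larson \cite{La}. Smooth plane curves were treated by Larson and Vemulapalli.

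\begin{thm}[\cite{LV}, Theorem 1.1]
Let $C$ be a general plane curve of degree $k$, and let $\pi:C\rightarrow\bb{P}^{1}$ be the projection from a point outside $C$. Let $m_{1}\leq\cdots\leq m_{k}$. The locus of line bundles $L$ with $\pi_{\ast}L\cong\bigoplus_{i}\OO(m_{i})$ is nonempty if and only if $m_{i+1}-m_{i}\leq 1$ for all $i$. In this case it is smooth of pure dimension $g-\#\{(i,j)\mid m_{i}-m_{j}\geq 2\}$.
\end{thm}

They proved a similar theorem for Hirzebruch surfaces, so the problem is solved on minimal rational surfaces. The most classical surface beyond these is the smooth cubic surface. Its curves are the normalizations of plane curves with six multiple points, and they can fill whole components of the Hilbert scheme of space curves, as in Mumford's example \cite{Mu}. The gonality and the Clifford index of curves on del Pezzo surfaces were studied by Pareschi and Knutsen (\cite{Pa}, \cite{Kn}). Upper bounds for $\dim W^{1}_{d}$, in the range needed for Green's conjecture, are due to Lelli-Chiesa \cite{LC} and were recently extended to further surfaces by Geiger and Kretschmer (\cite{GK1}, \cite{GK2}). We know of no earlier result which gives $\dim W^{r}_{d}$ for all $r$ and $d$ on a cubic surface.

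In this paper, we solve this problem for every smooth cubic surface and every class of curves on it. The answer is stated in terms of a sequence of line bundles found by Karpov and Nogin \cite{KN}, which we now recall.

Let $X\subset\bb{P}^{3}$ be a smooth cubic surface, written as a blow-up of $\bb{P}^{2}$ in six points. Let $e_{0}$ be the pullback of the class of a line, let $e_{1},\ldots,e_{6}$ be the exceptional classes, and let $H=-K_{X}=3e_{0}-e_{1}-\cdots-e_{6}$. We set $I=\bb{Z}\times\{1,2,3\}$ and define divisor classes $S_{n,a}$, $(n,a)\in I$, by
\begin{align*}
(S_{1,1},S_{1,2},S_{1,3})&=(e_{4},\ e_{5},\ e_{6}),\\
(S_{2,1},S_{2,2},S_{2,3})&=(e_{0}-e_{1},\ e_{0}-e_{2},\ e_{0}-e_{3}),\\
(S_{3,1},S_{3,2},S_{3,3})&=(H,\ e_{0},\ 2e_{0}-e_{1}-e_{2}-e_{3}),
\end{align*}
and $S_{n+3,a}=S_{n,a}+H$. Thus $H\cdot S_{n,a}=n$ and $S_{0,1}=0$. We call $n$ the \textit{level} of $(n,a)$. By the Riemann--Roch theorem, the Euler characteristic of $\OO(S_{n,a})$ is
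$$\chi_{n,a}=\begin{cases}(n+1)(n+2)/6 & \mbox{if }n\notin 3\bb{Z},\\ n(n+3)/6+\delta_{a,1} & \mbox{if }n\in 3\bb{Z}.\end{cases}$$

Every line bundle $L$ on a smooth curve $C\subset X$ has a resolution
\begin{equation}\label{eq:res}
0\longrightarrow P_{1}\longrightarrow P_{0}\longrightarrow L\longrightarrow 0
\end{equation}
in which $P_{0}$ and $P_{1}$ are direct sums of the $\OO(S_{i})$, $i\in I$ (see Proposition \ref{prop:type}). Let $\theta_{i}$ be the multiplicity of $\OO(S_{i})$ in $P_{0}$ minus its multiplicity in $P_{1}$. The array $\theta=(\theta_{i})_{i\in I}$ depends only on $L$, and we call it the \textit{type} of $L$. The line bundles of type $\theta$ form a locally closed subset $U^{\theta}(C)\subset\Pic(C)$, which we give the reduced structure.

\begin{dfn}\label{dfn:adm}
Let $\theta=(\theta_{n,a})$ be a nonzero array of integers with finite support and with sum zero. Let $n_{-}$ and $n_{+}$ be the lowest and the highest level in its support. We set
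$$t_{n}=\sum_{m>n}\sum_{a}\theta_{m,a},\qquad c_{n}=t_{n}+\sum_{a}\min(\theta_{n,a},0).$$
We say that $\theta$ is \textit{admissible} if the following conditions hold:
\begin{enumerate}
\item[(A1)] $c_{n}\geq 0$ for all $n$, and $c_{n}\geq 1$ for $n_{-}<n<n_{+}$;
\item[(A2)] $\theta_{n+1,b}-\theta_{n,a}\leq t_{n}$ for all $n,a,b$.
\end{enumerate}
We also set
$$\beta(\theta)=\sum_{n,a}\theta_{n,a}S_{n,a},\qquad \chi(\theta)=\sum_{n,a}\theta_{n,a}\chi_{n,a},\qquad h^{0}(\theta)=\sum_{n\geq 0}\sum_{a}\theta_{n,a}\chi_{n,a},$$
and
$$\rho(\theta)=1+\sum_{n}\binom{t_{n}}{2}-\frac{1}{2}\sum_{n,a}\theta_{n,a}^{2}.$$
\end{dfn}

Curves of genus zero need no discussion. Throughout the paper, $\beta$ denotes the class of a smooth connected curve of genus $g\geq 1$ on $X$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro1}
Let $C$ be a general member of $|\beta|$. Then $U^{\theta}(C)$ is nonempty if and only if $\theta$ is admissible and $\beta(\theta)=\beta$. In this case, $U^{\theta}(C)$ is smooth of pure dimension $\rho(\theta)$.
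\end{thm}

\begin{thm}[Theorem \ref{thm:wrd}]\label{thm:intro2}
Let $C$ be a general member of $|\beta|$. For all $r$ and $d$, we have
$$\dim W^{r}_{d}(C)=\max\rho(\theta),$$
where $\theta$ runs over the finitely many admissible arrays with
$$\beta(\theta)=\beta,\qquad\chi(\theta)=d+1-g,\qquad h^{0}(\theta)\geq r+1.$$
The locus $W^{r}_{d}(C)$ is empty if and only if there is no such array.
\end{thm}

By pulling back, these theorems apply to every del Pezzo surface of degree at least three (see Corollary \ref{cor:dp}).

\begin{exa}
Let $\beta=2H$, so that $C$ is a canonical curve of genus $4$. The table lists three of the admissible arrays with $d=3$. We write $\theta_{n}=(\theta_{n,1},\theta_{n,2},\theta_{n,3})$.
$$\begin{array}{cccc|c|c|c}
\theta_{-3} & \theta_{-2} & \theta_{-1} & \theta_{0} & (t_{-3},t_{-2},t_{-1}) & h^{0} & \rho\\ \hline
0 & -(2,2,2) & (2,2,2) & 0 & (0,6,0) & 0 & 4\\
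-(1,0,0) & -(1,1,1) & (1,1,1) & (1,0,0) & (1,4,1) & 1 & 3\\
-(2,0,0) & 0 & 0 & (2,0,0) & (2,2,2) & 2 & 0
\end{array}$$
They are the types of a general line bundle, of a general point of the theta divisor, and of the trigonal pencils.
\end{exa}

The overall plan is that of \cite{LV}: the pairs $(C,L)$ of a fixed type are parametrized by an open subset of a space of matrices, and one has to decide when the determinant map to $|\beta|$ is dominant. On the plane, resolutions such as (\ref{eq:res}) are classical (see \cite{Be}), and conditions similar to (A1) appear in \cite{CM} and \cite{DN}. Condition (A2) comes from the $27$ lines. Larson and Vemulapalli prove dominance by an explicit computation with differentials. We argue differently. A conormal vector to the image of the determinant map defines a flow on the generalized Jacobian attached to a plane section of $C$. We show that this flow must generate an abelian variety, and that this is impossible for a very general plane.

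We do not determine the closure relations among the strata, and we do not treat del Pezzo surfaces of degree one or two (see Remark \ref{rem:low}).

The paper is arranged as follows. Sections 2.1 and 2.2 collect properties of the line bundles $\OO(S_{i})$, and section 2.3 constructs the resolutions. In section 3.1, we compute the numerical invariants of an array. In section 3.2, we show that admissibility is equivalent to the smoothness of a general determinant. Section 4 contains the proof of dominance and of the main theorems.

\section{Resolutions}

\subsection{The helix}

The sequence $(\OO(S_{i}))_{i\in I}$ is a geometric helix in the sense of \cite{BS}. We check directly the few properties which we need.

The $27$ lines on $X$ have the classes $e_{j}$, $f_{jk}=e_{0}-e_{j}-e_{k}$, and $q_{j}=2e_{0}-(e_{1}+\cdots+e_{6})+e_{j}$. A \textit{root} is a class $\alpha$ with $H\cdot\alpha=0$ and $\alpha^{2}=-2$. We use the following standard facts (see \cite[V.4]{Ha} and \cite{Hb}). A root $\alpha$ and a line $\ell$ satisfy $|\alpha\cdot\ell|\leq 1$. A class is nef if and only if it has nonnegative degree on all lines. A nef class is base point free and has no higher cohomology.

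For $a\neq b$, the class $S_{n,a}-S_{n,b}$ is a root. We set $\ell^{n}_{ab}=S_{n+1,b}-S_{n,a}$. The matrix $\ell^{n}=(\ell^{n}_{ab})$ depends only on $n$ modulo $3$, and
$$\ell^{1}=\begin{pmatrix}f_{14}&f_{24}&f_{34}\\ f_{15}&f_{25}&f_{35}\\ f_{16}&f_{26}&f_{36}\end{pmatrix},\quad
\ell^{2}=\begin{pmatrix}q_{1}&e_{1}&f_{23}\\ q_{2}&e_{2}&f_{13}\\ q_{3}&e_{3}&f_{12}\end{pmatrix},\quad
\ell^{3}=\begin{pmatrix}e_{4}&e_{5}&e_{6}\\ q_{4}&q_{5}&q_{6}\\ f_{56}&f_{46}&f_{45}\end{pmatrix}.$$
Each line occurs exactly once. Two lines in the same row or in the same column of $\ell^{n}$ differ by a root, so they are disjoint.

\begin{lem}\label{lem:coh}
Let $R=S_{m,b}-S_{n,a}$ and $k=m-n$.
\begin{enumerate}[(1)]
\item If $k\leq 0$ and $R\neq 0$, then $H^{0}(R)=0$.
\item If $k\geq 2$, then $|R|$ is base point free. If $k=2$, it is a pencil of conics.
\item We have $H^{1}(R)=0$.
\item If $k\geq 1$, then $h^{0}(R)-h^{0}(R-H)=k$.
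\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $H\cdot R=k$. If $k\geq 2$, then $R$ is the sum of a nonnegative multiple of $H$ and one of $H-\ell$, $H+\alpha$, $H+\ell$, where $\ell$ is a line and $\alpha$ is zero or a root. These classes are nef. This proves (2), and it proves (3) for $k\geq 2$.

For $-1\leq k\leq 1$, the class $R$ is $0$, a root, or $\pm\ell$. In each case $h^{2}(R)=0$ and $h^{0}(R)=\chi(R)$, which gives (3). The case $k\leq-2$ follows by Serre duality, since $K_{X}-R=S_{n-3,a}-S_{m,b}$.

Let $D$ be a smooth plane section of $X$. By (3), we have $h^{0}(R)-h^{0}(R-H)=h^{0}(D,R|_{D})$. Since $D$ is an elliptic curve, (4) follows.
\end{proof}

We set $Q_{n}=\bigoplus_{a}\OO(S_{n,a})$. From the definition of the $S_{n,a}$, we see that $c_{1}(Q_{n+1})=c_{1}(Q_{n})+H$.

\begin{lem}\label{lem:koszul}
Let $S=S_{n,a}$. There are a vector bundle $Z$ and exact sequences
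$$0\rightarrow\OO(S)\rightarrow Q_{n+1}\rightarrow Z\rightarrow 0,\qquad 0\rightarrow Z\rightarrow Q_{n+2}\rightarrow\OO(S+H)\rightarrow 0.$$
\end{lem}

\begin{proof}
Let $\sigma_{b}$ and $\tau_{bc}$ be equations of the lines $\ell^{n}_{ab}$ and $\ell^{n+1}_{bc}$. The map $(\sigma_{b}):\OO(S)\rightarrow Q_{n+1}$ vanishes nowhere, so its cokernel $Z$ is a bundle of rank two.

For fixed $c$, the three products $\tau_{bc}\sigma_{b}$ define distinct members of a pencil. After rescaling the $\tau_{bc}$ by nonzero constants, we may therefore assume $\sum_{b}\tau_{bc}\sigma_{b}=0$. We obtain maps $\tau_{c}:Z\rightarrow\OO(S_{n+2,c})$. They are surjective because the lines $\ell^{n+1}_{bc}$, $b=1,2,3$, are disjoint.

Let $\{c,c',c''\}=\{1,2,3\}$. If $\tau_{c}\wedge\tau_{c'}$ were zero, then $\tau_{c}$ and $\tau_{c'}$ would have the same kernel and their targets would be isomorphic. Hence $\tau_{c}\wedge\tau_{c'}$ is a nonzero section of the class
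$$S_{n+2,c}+S_{n+2,c'}-c_{1}(Z)=S+H-S_{n+2,c''}=\ell^{n+2}_{c''a}.$$
These three lines are disjoint, so $(\tau_{c})$ embeds $Z$ in $Q_{n+2}$ as a subbundle. The quotient is a line bundle of class $S+H$.
\end{proof}

\subsection{A splitting criterion}

We call a vector bundle \textit{split} if it is a direct sum of line bundles $\OO(S_{i})$. By Lemma \ref{lem:coh}, we have
\begin{equation}\label{eq:ext}
\Ext^{1}(P,P')=0\quad\mbox{for split bundles }P,P'.
\end{equation}
The next lemma is an analogue of Horrocks' criterion. Statements of this kind are known from the theory of noncommutative crepant resolutions (\cite{VdB}, \cite{Iy}).

\begin{lem}\label{lem:horrocks}
Let $F$ be a vector bundle on $X$ such that $\Ext^{1}(\OO(S_{i}),F)=0$ for all $i\in I$. Then $F$ is split.
\end{lem}

\begin{proof}
Assume $F\neq 0$. Choose $S=S_{n,a}$ and a nonzero map $u:\OO(S)\rightarrow F$ with $n$ as large as possible. Then $\Hom(Q_{n+1},F)=0$ and $\Ext^{1}(Q_{n+2},F)=0$. Hence the connecting maps
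$$\Hom(\OO(S),F)\rightarrow\Ext^{1}(Z,F)\rightarrow\Ext^{2}(\OO(S+H),F)$$
given by Lemma \ref{lem:koszul} are injective. This means that $u\circ\kappa\neq 0$, where $\kappa\in\Ext^{2}(\OO(S+H),\OO(S))$ is the product of the two extension classes. By Serre duality, there is a map $u':F\rightarrow\OO(S)$ with $u'\circ u\circ\kappa\neq 0$. Then $u'\circ u$ is a nonzero scalar, so $\OO(S)$ is a direct summand of $F$. We conclude by induction on the rank.
\end{proof}

\subsection{Types of line bundles}

Since $\beta^{2}=2g-2+H\cdot\beta>0$, the class $\beta$ is nef and big. Hence every member of $|\beta|$ is connected, and
\begin{equation}\label{eq:dimbeta}
\dim|\beta|=\frac{1}{2}(\beta^{2}+H\cdot\beta).
\end{equation}
For a line bundle $L$ on a smooth curve in $|\beta|$, we set $h_{L}(j)=h^{0}(L(-S_{j}))$ for $j\in I$.

\begin{prop}\label{prop:type}
Let $L$ be a line bundle of degree $d$ on a smooth curve in $|\beta|$.
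\begin{enumerate}[(1)]
\item There is a resolution (\ref{eq:res}) with $P_{0}$ and $P_{1}$ split.
\item For any such resolution, the difference $\theta$ of the multiplicities in $P_{0}$ and $P_{1}$ is the unique finitely supported array such that
\begin{equation}\label{eq:hilb}
h_{L}(j)=\sum_{i\in I}\theta_{i}\,h^{0}(S_{i}-S_{j})\quad\mbox{for all }j\in I.
\end{equation}
It has sum zero, and $\beta(\theta)=\beta$, $\chi(\theta)=d+1-g$, $h^{0}(\theta)=h^{0}(L)$.
\item The bundles $P_{0}$ and $P_{1}$ can be chosen to depend only on $\theta$.
\item For fixed $\beta$ and $d$, only finitely many types occur.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $n_{0}\leq n_{1}$, depending only on $\beta$ and $d$, such that the degree of $L(-S_{n,a})$ is greater than $2g-2$ for $n\leq n_{0}+1$ and negative for $n>n_{1}$. Let
$$p:P_{0}=\bigoplus_{n_{0}\leq n\leq n_{1}}\bigoplus_{a}\Hom(\OO(S_{n,a}),L)\otimes\OO(S_{n,a})\longrightarrow L$$
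be the evaluation map.

Let $S=S_{n,a}$ with $n<n_{0}$. Then $\Ext^{1}(Q_{n+2},L)=0$ and $\Ext^{2}(\OO(S+H),L)=0$, so $\Ext^{1}(Z,L)=0$ in the notation of Lemma \ref{lem:koszul}. Hence every map $\OO(S)\rightarrow L$ factors through $Q_{n+1}$. By descending induction on the level, every map $\OO(S_{j})\rightarrow L$, $j\in I$, factors through $p$. In particular, $p$ is surjective. Its kernel $P_{1}$ is locally free because $L$ has projective dimension one on $X$. By (\ref{eq:ext}), we have $\Ext^{1}(\OO(S_{j}),P_{1})=0$ for all $j$. Thus $P_{1}$ is split by Lemma \ref{lem:horrocks}, and (1) holds.

Equation (\ref{eq:hilb}) follows from (\ref{eq:ext}). Suppose that two finitely supported arrays satisfy it, and let $j$ have maximal level in the support of their difference. By Lemma \ref{lem:coh} (1), the equation for this $j$ says that the difference vanishes at $j$, which is absurd. The other assertions of (2) follow by comparing ranks, first Chern classes and Euler characteristics, and by taking $j=(0,1)$ in (\ref{eq:hilb}).

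The type determines $d$ and $h_{L}$. Hence it determines the bundle $P_{0}$ constructed above, and then $P_{1}$. This proves (3). Finally, $h_{L}$ is bounded in terms of $\beta$ and $d$ at the levels $n_{0},\ldots,n_{1}$, and it is determined by $\beta$ and $d$ at all other levels. This proves (4).
\end{proof}

The proof shows that $U^{\theta}(C)\subset\Pic^{d}(C)$ is defined by prescribing finitely many values of $h_{L}$. Hence it is locally closed.

Conversely, let $\ph:P_{1}\rightarrow P_{0}$ be a map of split bundles of equal rank such that $\det\ph$ defines a smooth curve $C$. Then $\ph$ has corank one at every point of $C$, and its cokernel is a line bundle on $C$.

\begin{lem}\label{lem:orbit}
Let $\ph,\ph'\in\Hom(P_{1},P_{0})$ be injective, and suppose that both cokernels are isomorphic to a line bundle $L$ on a smooth curve in $|\beta|$. Then $\ph$ and $\ph'$ lie in the same orbit of $\Aut(P_{0})\times\Aut(P_{1})$. The stabilizer of $\ph$ has dimension $1+\dim\Hom(P_{0},P_{1})$.
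\end{lem}

\begin{proof}
Let $p,p':P_{0}\rightarrow L$ be the two quotient maps. By (\ref{eq:ext}), composition with $p$ or with $p'$ is a surjective linear map $\End(P_{0})\rightarrow\Hom(P_{0},L)$. The two images of $\Aut(P_{0})$ are dense open sets, so they meet. Hence $p'=p\circ u$ for an automorphism $u$, and $u$ carries $\ker p'$ onto $\ker p$. This proves the first assertion.

The stabilizer is open in the space of endomorphisms of the complex $P_{1}\rightarrow P_{0}$. This space is an extension of $\End(L)=\bb{C}$ by $\Hom(P_{0},P_{1})$.
\end{proof}

\section{Combinatorics}

\subsection{Numerical invariants}

In this section, $\theta$ is an array with finite support, with sum zero, and with $\beta(\theta)=\beta$. We set
$$\langle\theta,\theta\rangle=\sum_{i,j\in I}\theta_{i}\theta_{j}\,h^{0}(S_{i}-S_{j}).$$

\begin{lem}\label{lem:rho}
We have $\sum_{n}t_{n}=H\cdot\beta$ and $$\rho(\theta)=1-\langle\theta,\theta\rangle-\dim|\beta|.$$
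\end{lem}

\begin{proof}
Let $\bar{\theta}_{n}=\sum_{a}\theta_{n,a}$. Since $\sum_{n}\bar{\theta}_{n}=0$, we have $\sum_{n}t_{n}=\sum_{n}n\bar{\theta}_{n}=H\cdot\beta$.

Let $\langle\theta,\theta\rangle'=\sum_{i,j}\theta_{i}\theta_{j}h^{0}(S_{i}-S_{j}-H)$. By Lemma \ref{lem:coh} (3), Serre duality and the Riemann--Roch theorem,
$$\langle\theta,\theta\rangle+\langle\theta,\theta\rangle'=\sum_{i,j}\theta_{i}\theta_{j}\,\chi(S_{i}-S_{j})=-\beta^{2}.$$
By Lemma \ref{lem:coh} (1) and (4),
$$\langle\theta,\theta\rangle-\langle\theta,\theta\rangle'=\sum_{i}\theta_{i}^{2}+\sum_{m>n}(m-n)\bar{\theta}_{m}\bar{\theta}_{n}.$$
The last sum equals $\sum_{k}(\sum_{m>k}\bar{\theta}_{m})(\sum_{n\leq k}\bar{\theta}_{n})=-\sum_{k}t_{k}^{2}$. Therefore
$$2\langle\theta,\theta\rangle=-\beta^{2}+\sum_{i}\theta_{i}^{2}-\sum_{k}t_{k}^{2},$$
and the lemma follows from (\ref{eq:dimbeta}).
\end{proof}

We set
$$P^{+}=\bigoplus_{\theta_{i}>0}\OO(S_{i})^{\oplus\theta_{i}},\qquad P^{-}=\bigoplus_{\theta_{j}<0}\OO(S_{j})^{\oplus(-\theta_{j})},\qquad V_{\theta}=\Hom(P^{-},P^{+}).$$
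We view an element of $V_{\theta}$ as a square matrix. It has $\theta_{i}$ rows with label $i$ if $\theta_{i}>0$, and $-\theta_{j}$ columns with label $j$ if $\theta_{j}<0$. The entry in a row with label $i$ and a column with label $j$ is an arbitrary section of $\OO(S_{i}-S_{j})$. No row has the same label as a column. Hence an entry is zero unless the level of its row is greater than the level of its column. We have
\begin{equation}\label{eq:cn}
c_{n}=\#\{\mbox{rows of level}>n\}-\#\{\mbox{columns of level}\geq n\}.
\end{equation}
If all $c_{n}$ are nonnegative, then (\ref{eq:cn}) shows that there is no row of level $n_{-}$ and no column of level $n_{+}$.

\begin{rem}\label{rem:finite}
The admissible arrays of class $\beta$ can be listed explicitly. The numbers $t_{n}$, $n_{-}\leq n<n_{+}$, are positive and have sum $H\cdot\beta$. There are $t_{n}-c_{n}$ columns and $t_{n-1}-c_{n}$ rows of level $n$. Hence there are finitely many admissible arrays up to a shift by three levels. Such a shift corresponds to replacing $L$ by $L(H)$, and it increases $\chi(\theta)$ by $H\cdot\beta$.
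\end{rem}

\subsection{Smoothness of determinants}

We attach to $\theta$ a finite list of \textit{cuts} $(Y,\mca{R},\mca{C})$. Here $Y\subset X$ is a closed subset, $\mca{R}$ is a set of rows, and $\mca{C}$ is a set of columns. There are two kinds.
\begin{enumerate}[(i)]
\item For $n_{-}<n<n_{+}$, we take $Y=X$. The set $\mca{R}$ consists of the rows of level $>n$, and $\mca{C}$ consists of the columns of level $\geq n$. Then $\#\mca{R}-\#\mca{C}=c_{n}$.
\item For $\theta_{n,a}<0<\theta_{n+1,b}$, we take $Y=\ell^{n}_{ab}$. The set $\mca{R}$ consists of the rows of level $>n$ whose label is not $(n+1,b)$. The set $\mca{C}$ consists of the columns of level $>n$ together with those with label $(n,a)$. Then $\#\mca{R}-\#\mca{C}=t_{n}+\theta_{n,a}-\theta_{n+1,b}$.
\end{enumerate}
In both cases, an entry whose column lies in $\mca{C}$ and whose row does not lie in $\mca{R}$ vanishes on $Y$. So every $\ph\in V_{\theta}$ has the form
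\begin{equation}\label{eq:block}
\ph|_{Y}=\begin{pmatrix}\ph'&\ast\\ 0&\ph''\end{pmatrix},
\end{equation}
where $\ph'$ is the submatrix with rows $\mca{R}$ and columns $\mca{C}$.

\begin{prop}\label{prop:smooth}
The following conditions are equivalent:
\begin{enumerate}[(a)]
\item $\theta$ is admissible;
\item for general $\ph\in V_{\theta}$, the section $\det\ph$ defines a smooth curve;
\item $\theta$ is the type of a line bundle on some smooth curve in $|\beta|$.
\end{enumerate}
\end{prop}

The implication from (a) to (b) needs two lemmas. We call a position in the matrix \textit{active} at $x\in X$ if some entry allowed in this position does not vanish at $x$. By Lemma \ref{lem:coh}, the position with row label $(m,b)$ and column label $(n,a)$ is active at $x$ if and only if $m\geq n+2$, or $m=n+1$ and $x\notin\ell^{n}_{ab}$. For a set $\mca{J}$ of columns, let $\nu_{x}(\mca{J})$ be the set of rows which meet a column of $\mca{J}$ in an active position.

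\begin{lem}\label{lem:hall}
Let $\theta$ be admissible and let $x\in X$. Then $\ph(x)$ is invertible for general $\ph\in V_{\theta}$.
\end{lem}

\begin{proof}
The values of $\ph(x)$ in the active positions can be chosen freely. By Hall's marriage theorem, it is enough to show $\#\nu_{x}(\mca{J})\geq\#\mca{J}$ for every nonempty $\mca{J}$.

Let $n$ be the lowest level in $\mca{J}$. If $\nu_{x}(\mca{J})$ contains all rows of level $>n$, the inequality follows from $c_{n}\geq 0$. Otherwise $\nu_{x}(\mca{J})$ misses a row with some label $(n+1,b)$. Then $x\in\ell^{n}_{ab}$ for every label $(n,a)$ which occurs in $\mca{J}$. Lines in the same row or column of $\ell^{n}$ are disjoint, so $a$ and $b$ are unique. For the corresponding cut of the second kind, we have $\mca{J}\subset\mca{C}$ and $\nu_{x}(\mca{J})=\mca{R}$. The inequality now follows from (A2).
\end{proof}

\begin{lem}\label{lem:cut}
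Let $\theta$ be admissible, let $(Y,\mca{R},\mca{C})$ be a cut, and let $\ph\in V_{\theta}$ be general. Then at every $x\in Y$, the matrix $\ph'(x)$ is injective or the matrix $\ph''(x)$ is surjective.
\end{lem}

\begin{proof}
We first show that
$$\Sigma=\{(x,\ph)\in Y\times V_{\theta}\mid\ph'(x)\mbox{ is not injective}\}$$
has dimension at most $\dim V_{\theta}$. By Lemma \ref{lem:hall} and (\ref{eq:block}), the fiber of $\Sigma$ over any point of $Y$ is a proper closed subset of $V_{\theta}$. This gives the bound for the part of $\Sigma$ over the $27$ lines.

Let $x\in Y$ lie on no line, so that the cut is of the first kind. Let $v$ be a vector with nonempty support $\mca{J}\subset\mca{C}$, and let $m$ be the lowest level in $\mca{J}$. Then $n_{-}<m<n_{+}$. The equation $\ph(x)v=0$ imposes
$$\#\nu_{x}(\mca{J})\geq\#\mca{J}+c_{m}\geq\#\mca{J}+1$$
independent linear conditions on $\ph$. Up to scalars, $v$ depends on $\#\mca{J}-1$ parameters. Hence the fiber of $\Sigma$ over $x$ has codimension at least two, and the bound follows.

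We can therefore choose the entries of $\ph'$ so that $\ph'(x)$ is injective for all but finitely many $x\in Y$. The entries of $\ph''$ are independent of those of $\ph'$. By Lemma \ref{lem:hall} and (\ref{eq:block}), a general $\ph''$ is surjective at these finitely many points. So some $\ph$ has the required property. The property is open in $V_{\theta}$ because $Y$ is projective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Assume (a). Let $\mca{P}$ be the smooth variety of triples $(x,[v],[w])$, where $x\in X$, $0\neq v\in P^{-}(x)$, and $0\neq w\in P^{+}(x)^{\ast}$. The equations $w\,\ph(x)\,v=0$, $\ph\in V_{\theta}$, form a linear system on $\mca{P}$. Let $\ph$ be general. Then $\det\ph\neq 0$ by Lemma \ref{lem:hall}. By Bertini's theorem, the hypersurface in $\mca{P}$ defined by $\ph$ is smooth outside the base locus.

Suppose that $x$ is a singular point of the divisor of $\det\ph$. In local trivializations, there are nonzero $v$ and $w$ such that
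\begin{equation}\label{eq:sing}
\ph(x)v=0,\qquad w\ph(x)=0,\qquad w\,d\ph(x)\,v=0.
\end{equation}
Indeed, if $\ph(x)$ has corank one, then $w\,d\ph(x)\,v$ is proportional to the differential of $\det\ph$. If the corank is at least two, the last condition consists of two bilinear equations on a product of two projective spaces of positive dimension, and these have a common zero.

By (\ref{eq:sing}), the hypersurface is singular at $(x,[v],[w])$, so this point lies in the base locus. Let $\mca{J}$ be the support of $v$. Lying in the base locus means that the support of $w$ is disjoint from $\nu_{x}(\mca{J})$. Let $n$ be the lowest level in $\mca{J}$. If $\nu_{x}(\mca{J})$ contains all rows of level $>n$, then there are a row of level $\leq n$ and a column of level $n$. So $n_{-}<n<n_{+}$, and we take the cut of the first kind attached to $n$. Otherwise we take the cut of the second kind found in the proof of Lemma \ref{lem:hall}. In both cases, $x\in Y$, the vector $v$ is supported in $\mca{C}$, and $w$ is supported outside $\mca{R}$. Then $\ph'(x)v=0$ and $w\ph''(x)=0$, which contradicts Lemma \ref{lem:cut}. Hence (b) holds.

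Assume (b), and let $\det\ph$ define a smooth curve $C$. It is irreducible, and it is not a line since $g\geq 1$. The columns of level $\geq n$ have nonzero entries only in the rows of level $>n$. Since $\det\ph\neq 0$, we get $c_{n}\geq 0$ for all $n$. If $c_{n}=0$ for some $n_{-}<n<n_{+}$, then $\ph'$ and $\ph''$ in (\ref{eq:block}) are nonempty square matrices and $\det\ph=\pm\det\ph'\det\ph''$. Both factors have positive degree with respect to $H$, because all nonzero entries do. This contradicts the fact that $C$ is integral. Hence (A1) holds.

If (A2) fails for some $\theta_{n,a}<0<\theta_{n+1,b}$, then $\#\mca{R}<\#\mca{C}$ for the corresponding cut. So $\det\ph$ vanishes on $\ell^{n}_{ab}$, which is impossible. The other cases of (A2) follow from (A1). Indeed, $t_{n}+\theta_{n,a}-\theta_{n+1,b}$ is at least $c_{n}$ if $\theta_{n+1,b}\leq 0$, and it is at least $c_{n+1}$ if $\theta_{n,a}\geq 0$. Hence (a) holds.

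Condition (b) implies (c) by taking the cokernel of $\ph$. Finally, assume (c). Take a resolution (\ref{eq:res}), and write $P_{0}=P^{+}\oplus Q$ and $P_{1}=P^{-}\oplus Q$. A general element of $\Hom(P_{1},P_{0})$ has a determinant which defines a smooth curve, and its component $Q\rightarrow Q$ is invertible. The Schur complement of this component lies in $V_{\theta}$ and defines the same curve. Hence (b) holds.
\end{proof}

\section{Brill--Noether strata and the dimension formula}

\subsection{Notation}

Let $\theta$ be admissible with $\beta(\theta)=\beta$. By Proposition \ref{prop:smooth}, it is a type. Let $P_{0}$ and $P_{1}$ be the split bundles given by Proposition \ref{prop:type} (3). Let $V\subset\Hom(P_{1},P_{0})$ be the nonempty open set of maps whose determinant defines a smooth curve, and let
$$\delta:V\longrightarrow|\beta|$$
be the determinant map. The cokernels of the elements of $V$ are exactly the line bundles of type $\theta$ on smooth curves in $|\beta|$. Let $B$ be the closure of $\delta(V)$. Our goal is to show $B=|\beta|$.

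As in Lazarsfeld's work \cite{Lz}, we use generic smoothness. There is a dense smooth open subset $B^{\circ}\subset B$ over which $\delta:V\rightarrow B$ is smooth and surjective. In sections 4.2 and 4.3, we fix $C\in B^{\circ}$ and write $U=U^{\theta}(C)$. The scheme-theoretic fiber $V_{C}=\delta^{-1}(C)$ is smooth of pure dimension $\dim V-\dim B$. Taking cokernels gives a surjective morphism $\lambda:V_{C}\rightarrow U$.

The tangent space to $|\beta|$ at $C$ is $H^{0}(\OO_{C}(\beta))$. Since $\omega_{C}=\OO_{C}(\beta-H)$, its dual is $H^{1}(\OO_{C}(-H))$. We denote by
$$N\subset H^{1}(\OO_{C}(-H))$$
the annihilator of the tangent space $T_{C}B$.

\subsection{Tangent and conormal vectors}

For $\eta\in H^{1}(\OO_{C})$, let $L_{\eta}$ be the corresponding deformation of $L$ over $\bb{C}[\ep]$, $\ep^{2}=0$. Recall that a section $\sigma$ of $L$ extends to $L_{\eta}$ if and only if $\eta\cup\sigma=0$. Along a tangent vector to a reduced subvariety of $\Pic(C)$ on which $h^{0}$ is constant, all sections extend (see \cite[IV.4]{ACGH}).

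\begin{prop}\label{prop:tangent}
The variety $U$ is smooth of pure dimension $$\rho(\theta)+\dim|\beta|-\dim B.$$ Its tangent space at $L$ is
$$T_{L}=\{\eta\in H^{1}(\OO_{C})\mid\eta\cup\sigma=0\mbox{ for all }i\in I\mbox{ and }\sigma\in H^{0}(L(-S_{i}))\}.$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:orbit}, the fibers of $\lambda$ are the orbits of the connected group $\Aut(P_{0})\times\Aut(P_{1})$. They all have dimension
$$o=\dim\End(P_{0})+\dim\End(P_{1})-\dim\Hom(P_{0},P_{1})-1.$$
Hence $U$ has pure dimension $\dim V_{C}-o=1-\langle\theta,\theta\rangle-\dim B$. By Lemma \ref{lem:rho}, this is the stated number. The Zariski tangent space of $U$ at $L$ is contained in $T_{L}$. It remains to show $\dim T_{L}\leq\dim V_{C}-o$.

Let $L=\lambda(\ph)$ and $\eta\in T_{L}$. The quotient map $P_{0}\rightarrow L$ is given by sections of the bundles $L(-S_{i})$, so it extends to a surjection $P_{0}[\ep]\rightarrow L_{\eta}$. The kernel is a flat deformation of $P_{1}$, and it is trivial by (\ref{eq:ext}). Thus $L_{\eta}$ is the cokernel of $\ph+\ep\psi$ for some $\psi\in\Hom(P_{1},P_{0})$. The section $\det(\ph+\ep\psi)$ generates the zeroth Fitting ideal of $L_{\eta}$, which is the ideal of $C\times\mathrm{Spec}\,\bb{C}[\ep]$. Therefore $\psi$ is tangent to $V_{C}$, and $d\lambda(\psi)=\eta$. Since $d\lambda$ vanishes on the tangent space to the orbit of $\ph$, the inequality follows.
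\end{proof}

\begin{lem}\label{lem:conormal}
Let $\xi\in N$, $L\in U$, $i\in I$, and $\sigma\in H^{0}(L(-S_{i}))$. Then $\xi\cup\sigma=0$ in $H^{1}(L(-S_{i}-H))$.
\end{lem}

\begin{proof}
By Serre duality, it suffices to show that $\sigma\sigma'\in T_{C}B$ for every $\sigma'\in H^{0}(L^{-1}(\beta+S_{i}))$.

Let $L=\lambda(\ph)$, with quotient map $p:P_{0}\rightarrow L$. The adjugate $\adj\ph:P_{0}\rightarrow P_{1}(\beta)$ has rank one along $C$. Its restriction to $C$ factors as $\iota\circ p$, where $\iota:L\rightarrow P_{1}(\beta)|_{C}$ is a subbundle. The differential of $\delta$ at $\ph$ is
$$\psi\longmapsto\tr(\adj\ph\circ\psi)|_{C}=p\circ\psi\circ\iota\in\Hom(L,L(\beta))=H^{0}(\OO_{C}(\beta)).$$
The transpose of $\iota$ is a surjection $P_{1}^{\ast}\rightarrow L^{-1}(\beta)$. It vanishes on the image of the transpose of $\ph$, whose cokernel is a line bundle on $C$. So we have an exact sequence
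$$0\longrightarrow P_{0}^{\ast}\longrightarrow P_{1}^{\ast}\longrightarrow L^{-1}(\beta)\longrightarrow 0.$$
By (\ref{eq:ext}), we can lift $\sigma$ to a map $u:\OO(S_{i})\rightarrow P_{0}$ and $\sigma'$ to a map $u':P_{1}\rightarrow\OO(S_{i})$. The differential of $\delta$ sends $u\circ u'$ to $\sigma\sigma'$.
\end{proof}

\subsection{Dominance}

We consider planes $\Pi\subset\bb{P}^{3}$ which meet $C$ transversally, and we write $\Gamma=\Pi\cap C$. Since $g\geq 1$, the set $\Gamma$ has at least three points. The variety
$$\mca{I}=\{(\Pi,\gamma,\gamma')\mid\gamma,\gamma'\in\Gamma,\ \gamma\neq\gamma'\}$$
is open in a $\bb{P}^{1}$-bundle over the complement of the diagonal in $C\times C$. So it is irreducible, it dominates $C\times C$, and it has finite fibers over the space of planes. We use this as in the uniform position principle (see \cite[III.1]{ACGH}).

\begin{lem}\label{lem:torus}
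Let $M$ be a line bundle on $C$ with $h^{0}(M)>0$ and $h^{1}(M)>0$. Let $\Pi$ be general, and let $\Lambda$ be the image of $H^{0}(M)$ in $H^{0}(M|_{\Gamma})$. Then a function $z\in\bb{C}^{\Gamma}$ with $z\Lambda\subset\Lambda$ is constant.
\end{lem}

\begin{proof}
The functions $z$ with $z\Lambda\subset\Lambda$ form a unital subalgebra of $\bb{C}^{\Gamma}$. Such a subalgebra consists of the functions which are constant on the blocks of a partition of $\Gamma$. The condition that $\gamma$ and $\gamma'$ lie in the same block defines a constructible subset of $\mca{I}$. Hence, for general $\Pi$, either there is only one block or all blocks are single points.

Suppose that all blocks are single points. Then $\Lambda$ is a coordinate subspace. For general $\Pi$, no point of $\Gamma$ is a base point of $M$, so $\Lambda=H^{0}(M|_{\Gamma})$. Multiplying by powers of a linear form which has no zero on $\Gamma$, we see that $H^{0}(M(kH))\rightarrow H^{0}(M(kH)|_{\Gamma})$ is surjective for all $k\geq 0$. Hence $H^{1}(M((k-1)H))\rightarrow H^{1}(M(kH))$ is injective for all $k\geq 0$. This gives $H^{1}(M)=0$, a contradiction.
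\end{proof}

Let $J=\Pic^{0}(C)$. The generalized Jacobian $J_{\Gamma}$ parametrizes pairs $(A,\tau)$, where $A\in J$ and $\tau$ is a trivialization of $A|_{\Gamma}$. It is a commutative algebraic group with an exact sequence
$$1\longrightarrow T\longrightarrow J_{\Gamma}\longrightarrow J\longrightarrow 1,\qquad T=(\bb{C}^{\times})^{\Gamma}/\bb{C}^{\times}.$$
Its Lie algebra is $H^{1}(\OO_{C}(-\Gamma))$. We identify this space with $H^{1}(\OO_{C}(-H))$ by means of an equation of $\Pi$.

\begin{lem}\label{lem:abelian}
For very general $\Pi$, the group $J_{\Gamma}$ contains no nonzero abelian variety.
\end{lem}

\begin{proof}
Let $\mca{L}$ be a Poincar\'e bundle on $C\times J$, normalized at a point of $C$, and let $\mca{L}_{x}$ be its restriction to $\{x\}\times J$. Let $G$ be a nonzero abelian variety with a homomorphism $G\rightarrow J$ whose kernel is finite. Pulling back $\mca{L}_{x}$ defines a morphism $a_{G}:C\rightarrow\Pic^{0}(G)$. It is the composition of an Abel--Jacobi embedding $C\rightarrow\Pic^{0}(J)$ with the surjection $\Pic^{0}(J)\rightarrow\Pic^{0}(G)$. Since $C$ generates its Jacobian, $a_{G}$ is not constant. Hence the equation $a_{G}(\gamma)=a_{G}(\gamma')$ defines a proper closed subset of $\mca{I}$, and $a_{G}$ is not constant on $\Gamma$ for general $\Pi$.

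Up to isomorphism, $G\rightarrow J$ is determined by a sublattice of $H_{1}(J,\bb{Z})$. So there are only countably many of them, and for very general $\Pi$ no $a_{G}$ is constant on $\Gamma$.

Now suppose that $G\subset J_{\Gamma}$ is a nonzero abelian variety. Then $G\cap T$ is finite. The universal line bundle on $C\times G$ is trivial on $\Gamma\times G$, and it differs from the pullback of $\mca{L}$ by a line bundle from $G$. Hence $a_{G}$ is constant on $\Gamma$, a contradiction.
\end{proof}

The flows in the next proof are analogous to the Hamiltonian flows of spectral curves in \cite{Ma}, but we do not need a Poisson structure.

\begin{prop}\label{prop:dom}
We have $B=|\beta|$.
\end{prop}

\begin{proof}
Fix $L_{0}\in U$, and let $d$ be its degree.

Suppose first that for every $i\in I$, one of $h^{0}(L_{0}(-S_{i}))$ and $h^{1}(L_{0}(-S_{i}))$ is zero. This condition determines the type. It is open in the relative Picard variety of degree $d$ over the smooth members of $|\beta|$, since it is automatic for all but finitely many $i$. The relative Picard variety is smooth over its base. Hence $\theta$ occurs on a general member of $|\beta|$, and $B=|\beta|$.

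We may therefore assume that $M=L_{0}(-S_{n,a})$ satisfies $h^{0}(M)>0$ and $h^{1}(M)>0$ for some $(n,a)$. Choose $\Pi$ such that Lemmas \ref{lem:torus} and \ref{lem:abelian} hold. By Proposition \ref{prop:tangent},
$$\tilde{U}=\{(A,\tau)\in J_{\Gamma}\mid L_{0}\otimes A\in U\}$$
is a smooth locally closed subvariety of $J_{\Gamma}$. It contains $T$. For $(A,\tau)\in\tilde{U}$, restriction to $\Gamma$ followed by $\tau$ gives a map $H^{0}(M\otimes A)\rightarrow H^{0}(M|_{\Gamma})$. Its source has dimension $h_{L_{0}}(n,a)$ and its kernel has dimension $h_{L_{0}}(n+3,a)$. Both are constant on $\tilde{U}$. So the images define a morphism $\mu$ from $\tilde{U}$ to a Grassmannian of subspaces of $H^{0}(M|_{\Gamma})$.

Assume $B\neq|\beta|$, and take $0\neq\xi\in N$. We regard $\xi$ as an invariant vector field on $J_{\Gamma}$. We claim that it is tangent to $\tilde{U}$ and that $d\mu(\xi)=0$ at every point of $\tilde{U}$.

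Represent $\xi$ by a \v{C}ech cocycle $(\xi_{kl})$ of functions which vanish on $\Gamma$. At $(A,\tau)\in\tilde{U}$, the vector $\xi$ is the deformation which multiplies the transition functions of $A$ by $1+\ep\xi_{kl}$ and keeps $\tau$. Let $L=L_{0}\otimes A$ and $\sigma\in H^{0}(L(-S_{i}))$. By Lemma \ref{lem:conormal}, we can write $\xi_{kl}\sigma=\sigma_{k}-\sigma_{l}$ with local sections $\sigma_{k}$ which vanish on $\Gamma$. The sections $\sigma+\ep\sigma_{k}$ glue. Hence $\sigma$ extends to the deformation without changing its values on $\Gamma$. The existence of these extensions shows that $\xi$ is tangent to $\tilde{U}$, by Proposition \ref{prop:tangent}. The statement about their values gives $d\mu(\xi)=0$. This proves the claim.

Let $F$ be the fiber of $\mu$ through the identity of $J_{\Gamma}$. It is locally closed in $J_{\Gamma}$, and $F\cap T=\{1\}$ by Lemma \ref{lem:torus}. Since $\tilde{U}$ is smooth, the claim shows that $\exp(s\xi)\in F$ for all small $s\in\bb{C}$.

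Let $G$ be the Zariski closure of $\exp(\bb{C}\xi)$. It is a nontrivial connected algebraic subgroup of $J_{\Gamma}$, and the points $\exp(s\xi)$ with small $s$ are already Zariski dense in it. Thus $G$ lies in the closure of $F$, and $F\cap G$ is an open neighborhood of the identity in $G$. It follows that the identity is isolated in $G\cap T$, so $G\cap T$ is finite. Then $G$ is isogenous to its image in $J$, and hence it is an abelian variety. This contradicts Lemma \ref{lem:abelian}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{thm}\label{thm:main}
Let $X$ be a smooth cubic surface, and let $\beta$ be the class of a smooth connected curve of genus $g\geq 1$ on $X$.
\begin{enumerate}[(1)]
\item If $U^{\theta}(C)\neq\emptyset$ for some smooth $C\in|\beta|$, then $\theta$ is admissible and $\beta(\theta)=\beta$.
\item There is a dense open subset $\Omega\subset|\beta|$ with the following property. For every $C\in\Omega$ and every admissible $\theta$ with $\beta(\theta)=\beta$, the variety $U^{\theta}(C)$ is nonempty and smooth of pure dimension $\rho(\theta)$.
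\item For every such $\theta$, the pairs $(C,L)$ with $C\in|\beta|$ smooth and $L\in U^{\theta}(C)$ form an irreducible unirational variety.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Propositions \ref{prop:type} and \ref{prop:smooth}. For a single $\theta$, Propositions \ref{prop:tangent} and \ref{prop:dom} prove (2) with $\Omega=B^{\circ}$. By Remark \ref{rem:finite}, there are finitely many $\theta$ up to twisting by $\OO(H)$, so one open set works for all of them. The variety in (3) is the image of the open subset $V$ of a vector space.
\end{proof}

\begin{thm}\label{thm:wrd}
Let $C\in\Omega$. Let $\Theta^{r}_{d}$ be the finite set of admissible arrays $\theta$ with $\beta(\theta)=\beta$, $\chi(\theta)=d+1-g$, and $h^{0}(\theta)\geq r+1$. Then $W^{r}_{d}(C)$ is nonempty if and only if $\Theta^{r}_{d}$ is nonempty. In this case,
$$\dim W^{r}_{d}(C)=\max_{\theta\in\Theta^{r}_{d}}\left(1+\sum_{n}\binom{t_{n}}{2}-\frac{1}{2}\sum_{n,a}\theta_{n,a}^{2}\right).$$
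\end{thm}

\begin{proof}
By Proposition \ref{prop:type} (2) and Theorem \ref{thm:main} (1), the set $W^{r}_{d}(C)$ is the disjoint union of the $U^{\theta}(C)$ with $\theta\in\Theta^{r}_{d}$. Now apply Theorem \ref{thm:main} (2).
\end{proof}

\begin{cor}\label{cor:dp}
Let $X'$ be a smooth del Pezzo surface of degree at least three, and let $\beta'$ be the class of a smooth connected curve of genus $g\geq 1$ on $X'$. Let $\pi:X\rightarrow X'$ be the blow-up of $K_{X'}^{2}-3$ general points. Then Theorem \ref{thm:wrd} holds for a general member of $|\beta'|$, with $\beta=\pi^{\ast}\beta'$.
\end{cor}

\begin{proof}
The surface $X$ is a smooth cubic surface, and pullback identifies $|\beta'|$ with $|\beta|$. A general member of $|\beta'|$ avoids the points which are blown up, so it is isomorphic to its pullback.
\end{proof}

We also obtain determinantal representations of forms in four variables modulo a cubic.

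\begin{cor}
Let $f$ be a cubic form in four variables which defines a smooth surface, and let $k,m\geq 1$. A general form of degree $km$ is congruent modulo $f$ to the determinant of a $k\times k$ matrix of forms of degree $m$.
\end{cor}

\begin{proof}
Let $\theta_{0,1}=k$ and $\theta_{-3m,1}=-k$, and let all other entries be zero. Then $t_{n}=k$ for $-3m\leq n<0$. The array is admissible and $\beta(\theta)=kmH$. By Proposition \ref{prop:dom}, the map $\delta$ is dominant. Passing to Schur complements as in the proof of Proposition \ref{prop:smooth}, we see that the determinant map on $V_{\theta}$ is also dominant. Finally, every section of $\OO_{X}(mH)$ is the restriction of a form of degree $m$.
\end{proof}

\begin{rem}\label{rem:low}
Del Pezzo surfaces of lower degree behave differently. On a surface of degree two, a general $k\times k$ matrix of anticanonical sections has a determinant which defines a smooth curve. This curve is always pulled back from the plane under the anticanonical double cover, so it is not a general member of $|-kK|$ when $k\geq 2$. Thus the analogue of Proposition \ref{prop:dom} fails there.
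\end{rem}

\end{document}
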